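\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}

\newcommand{\dfn}{\doteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cinfty}{\mathscr{C}^\infty}
\newcommand{\A}{\mathscr{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\wh}{\widehat}

\title[Hilbert's nineteenth problem for subelliptic systems]{Hilbert's nineteenth problem for subelliptic systems with symplectic characteristics}
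\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a smooth solution $u$ of a real-analytic, fully nonlinear system of any order is real-analytic, provided the linearization at $u$ is maximally hypoelliptic with respect to a distribution with symplectic annihilator (a contact structure, for instance). No symmetry is required, and the distribution may depend on $u$. In particular, smooth strictly pseudoconvex hypersurfaces of constant Levi curvature are real-analytic. We also obtain a global theorem on compact manifolds, for H\"ormander systems of any step with enough infinitesimal symmetries.
\end{abstract}

\maketitle

\section*{Introduction}

One of the oldest questions in regularity theory, the nineteenth in Hilbert's list, asks whether the solutions of a real-analytic equation $F(x, j^m u) = 0$ must be real-analytic. If the linearization $L$ of the equation at $u$ is elliptic they are, by the theorems of Bernstein, Petrowsky and Morrey~\cite{bernstein, petrowsky, morrey}. When ellipticity degenerates the question splits in two. The passage from finite to infinite smoothness is well understood if $L$ is maximally hypoelliptic with respect to a family of H\"ormander vector fields~\cite{xu, street}. The passage from smoothness to analyticity, which concerns us here, may fail even for linear sums of squares~\cite{bg}.

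In the linear theory two mechanisms are known to rule out this failure. The first is global and relies on symmetry. It goes back to Cordaro and Himonas~\cite{ch} and Christ~\cite{christ}. Ara\'ujo, Ferra and Ragognette~\cite{afr} have shown that on $T \times G$, with $G$ a compact Lie group, global hypoellipticity implies global analytic hypoellipticity for $G$-invariant operators that are elliptic in $T$. The second mechanism is local and requires the characteristic set to be a symplectic manifold. This is the theorem of Tartakoff~\cite{tartakoff} and Treves~\cite{treves}, extended by M\'etivier~\cite{metivier} and reproved by Sj\"ostrand~\cite{sjostrand}.

For nonlinear equations only special cases seem to have been treated. Tartakoff and Zanghirati~\cite{tz} proved local analyticity for model sums of squares of nonlinear vector fields, and Derridj and Tartakoff~\cite{dt} proved a global result for a class of quasilinear ones. Koch, Petrosyan and Shi~\cite{kps} handled a fully nonlinear perturbation of the Baouendi-Grushin operator that arises in the Signorini problem. There are two obstacles to a general theory. The microlocal weights used in the linear proofs are not adapted to products. Moreover, the characteristic set moves with the solution, so it is not known in advance to be real-analytic.

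Our main result, Theorem~\ref{thm:main}, is the nonlinear counterpart of the Tartakoff-Treves-M\'etivier theorem for characteristic sets of constant rank: \emph{a smooth solution $u$ of a real-analytic system is real-analytic whenever $L$ is maximally hypoelliptic with respect to a smooth distribution whose annihilator is symplectic}. The order of the system and the corank of the distribution are arbitrary, and the hypothesis involves only the linearization at the given solution. For a scalar equation of second order it suffices that $(\del F / \del u_{ij})$ be nonnegative and of constant rank along $u$, with a contact structure as its range. This applies to the equations of prescribed Levi curvature, whose solutions were shown to be smooth in~\cite{clm, ml}. It also applies to the CR and quaternionic contact Yamabe equations (Corollary~\ref{cor:applications}).

As in~\cite{afr}, the central step is to show that $u$ is an analytic vector for a suitable operator. Since no group is available, we lift the problem to the sphere bundle of the characteristic set, which is a contact manifold. There we use a contact vector field $W$ that is built from $u$ and vanishes on the boundary of a ball (Section~\ref{sec:symplectic}). Being a derivation, $W$ behaves well with respect to products. In corank at least two it does not preserve the original distribution, and the resulting errors have higher order than the maximal estimate can absorb. They are controlled by an integration by parts along the spheres (Lemma~\ref{lem:key}). The estimates are closed in Section~\ref{sec:vectors}. Deducing analyticity from a family of diffeomorphisms is an idea of Angenent~\cite{angenent}, and flows of vector fields with polynomial cutoffs were used in this way in~\cite{kps}. Deformations tangent to the characteristic set appear in~\cite{sjostrand}, and in corank one $W$ is essentially the first of Tartakoff's localized derivatives~\cite{tartakoff}. No linear theorem on analytic hypoellipticity is used.

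In Section~\ref{sec:global} we return to compact manifolds and obtain a nonlinear theorem in the spirit of~\cite{ch, christ, afr} (Theorem~\ref{thm:global}). There the vector fields may have any step, the symmetries need not generate a compact group, and the equation need not be invariant. We do require maximal hypoellipticity, so the non-subelliptic operators covered by~\cite{afr} are not included. The local problem for characteristic sets of variable rank is not treated.

\section{Preliminaries}

Let $M$ be an open subset of $\R^n$ or, in Section~\ref{sec:global}, a compact real-analytic manifold. Functions are real and may be vector-valued; complex systems are covered by separating real and imaginary parts. Given a family of vector fields $X = (X_1, \ldots, X_d)$ and a word $I = (i_1, \ldots, i_\ell)$, we write $X^I \dfn X_{i_1} \cdots X_{i_\ell}$, $|I| \dfn \ell$ and $Xf \dfn (X_1 f, \ldots, X_d f)$.

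\begin{Def}
  Let $X$ be a family of smooth real vector fields satisfying H\"ormander's bracket condition. A (possibly rectangular) system $L$ is \emph{maximally hypoelliptic of order $m \geq 1$} with respect to $X$ if $L = \sum_{|I| \leq m} A_I X^I$ with smooth coefficients and, for smooth $w$ supported in any fixed compact set,
  \begin{equation}
    \label{eq:maximal}
    \sum_{|I| \leq m} \| X^I w \|_{L^2} \leq C \left( \| L w \|_{L^2} + \| w \|_{L^2} \right).
  \end{equation}
\end{Def}

\begin{Lem}
  \label{lem:maximal}
  Let $L$ be as above.
  \begin{enumerate}
  \item Its principal symbol $\ell(x, \xi)$ is injective whenever $\xi$ does not annihilate all the $X_j(x)$.
  \item If $\LL = \mathrm{diag}(L, \ldots, L) + \sum_{|I| < m} B_I X^I$ with smooth $B_I$ then, for $w$ supported in a fixed compact set,
    \begin{equation}
      \label{eq:maximal2}
      \sum_{|I| \leq m} \| X^I w \|_{L^2} \leq C \left( \| \LL w \|_{L^2} + \| w \|_{H^{-1}} \right).
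    \end{equation}
  \end{enumerate}
\end{Lem}
\begin{proof}
  For (1), apply~\eqref{eq:maximal} to $e^{i \lambda x \cdot \xi} w$, divide by $\lambda^m$, let $\lambda \to \infty$ and concentrate $w$ at a point. For (2), recall H\"ormander's estimate $\| w \|_{H^\epsilon} \leq C (\| Xw \|_{L^2} + \| w \|_{L^2})$, valid for some $\epsilon > 0$~\cite{hormander}. It shows that the norm $\sum_{|I| < m} \| X^I w \|_{L^2}$ is compact relative to the left-hand side of~\eqref{eq:maximal}. By Ehrling's lemma it is bounded by an arbitrarily small multiple of the latter plus $C \| w \|_{H^{-1}}$.
\end{proof}

Fix a smooth function $u$ on $M$ and denote by $j^r u$ its derivatives of order at most $r$. We say that a smooth function $c$ belongs to $\A_r$ if, near each point,
\begin{equation*}
  c(x) = \mathsf{c}(x, j^r u(x)) \quad \text{with $\mathsf{c}$ real-analytic}.
\end{equation*}
We allow $c$ and $\mathsf{c}$ to depend on auxiliary variables, and set $\A \dfn \bigcup_r \A_r$. Each $\A_r$ is an algebra that contains the inverses of its nonvanishing elements, and $\del_{x_i} \A_r \subset \A_{r+1}$.

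Next let $S$ be a compact manifold, possibly with boundary, carrying a smooth density and a smooth vector field $W$. To $f \in \cinfty(S)$ we attach the formal series
\begin{equation*}
  \wh{f} \dfn \sum_{k \geq 0} f_k a^k, \quad f_k \dfn \frac{W^k f}{k!},
\end{equation*}
which is the Taylor series of $f$ along the flow of $W$. Thus $\wh{fg} = \wh{f} \, \wh{g}$ and $\del_a \wh{f} = \wh{Wf}$. Given $N \in \mathbb{N}$ and $0 \leq \tau \leq 1$, we measure a formal series $g = \sum g_k a^k$ with coefficients in $\cinfty(S)$ by
\begin{equation*}
  \| g \| \dfn \sum_{k = 0}^N \tau^k \| g_k \|_{L^2(S)},
  \qquad
  | g |_j \dfn \sum_{k = 0}^N \tau^k \| g_k \|_{\mathscr{C}^j(S)}.
\end{equation*}
The $\mathscr{C}^j$ norms are taken submultiplicative, so that $|g g'|_j \leq |g|_j |g'|_j$ and $\| g g' \| \leq |g|_0 \| g' \|$. Notice also that $\int_0^a g = a \tilde{g}$ with $|\tilde{g}|_j \leq |g|_j$.

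\begin{Lem}
  \label{lem:transport}
  Let $E$ be a column of vector fields on $S$ such that $[E, W] = \Gamma E$ for a smooth matrix $\Gamma$. Let $\MM$ be the formal series determined by $\del_a \MM = \MM \wh{\Gamma}$ and $\MM|_{a = 0} = \mathrm{Id}$. Then
  \begin{equation}
    \label{eq:transport}
    E \wh{f} = \MM \, \wh{Ef}, \quad \forall f \in \cinfty(S).
  \end{equation}
  Moreover, $|\MM|_j \leq 2 |\mathrm{Id}|_j$ if $\tau |\wh{\Gamma}|_j \leq 1/2$.
\end{Lem}
\begin{proof}
  The difference $\mathcal{D}(f) \dfn E \wh{f} - \MM \wh{Ef}$ vanishes at $a = 0$. Since $EW = WE + \Gamma E$, it satisfies $\del_a \mathcal{D}(f) = \mathcal{D}(Wf)$, so all its coefficients vanish. The bound follows from $\MM = \mathrm{Id} + \int_0^a \MM \wh{\Gamma}$.
\end{proof}

\section{A class of nonlinear systems}

From now on $u$ is a smooth solution of
\begin{equation}
  \label{eq:F}
  F(x, j^m u(x)) = 0,
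\end{equation}
where $F$ is vector-valued and real-analytic near the graph of $j^m u$. The linearization of~\eqref{eq:F} at $u$ is
\begin{equation*}
  L w \dfn \frac{\dd}{\dd \epsilon} \Big|_{\epsilon = 0} F(x, j^m (u + \epsilon w)).
\end{equation*}

A smooth subbundle $H \subset TM$ of rank $d \geq 1$ and corank $\kappa \geq 1$ is called \emph{fat} if, for every nonzero covector $\omega$ annihilating $H_x$, the form $(Y, Y') \mapsto \omega([Y, Y'])$ is nondegenerate on $H_x$. Equivalently, the annihilator of $H$ is a symplectic submanifold of $T^*M \setminus 0$. For $\kappa = 1$ this says that $H$ is a contact structure. A fat distribution satisfies $H + [H, H] = TM$.

\begin{Def}
  The pair $(F, u)$ belongs to \emph{class $\mathcal{S}$} if there is a smooth fat distribution $H$ such that $L$ is maximally hypoelliptic of order $m$ with respect to the local frames of $H$.
\end{Def}

We first show that $H$ is determined by $u$ in an analytic way. Near a given point, taken as the origin, we choose linear coordinates $x = (y, t) \in \R^d \times \R^\kappa$ in which $H$ has a frame
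\begin{equation}
  \label{eq:frame}
  X_j = \del_{y_j} + \sum_{l = 1}^\kappa h_{jl}(x) T_l, \quad T_l \dfn \del_{t_l}.
\end{equation}
All the brackets $[X_i, X_j]$ and $[X_j, T_l]$ are then combinations of $T_1, \ldots, T_\kappa$.

\begin{Lem}
  \label{lem:frame}
  If $(F, u)$ belongs to class $\mathcal{S}$ then, near the origin:
  \begin{enumerate}
  \item $h_{jl} \in \A$;
  \item each $T_l$ is an $\A$-combination of the $X_i X_j$;
  \item $L = \sum_{|I| \leq m} A_I X^I$ with $A_I \in \A$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  The principal symbol of $L$ has coefficients in $\A_m$ and satisfies $\ell(x, \xi', \xi'') = \ell(x, \xi' + h \xi'', 0)$. Hence
  \begin{equation*}
    \del_{\xi''_l} \ell(x, \xi', 0) = \sum_{j = 1}^d h_{jl}(x) \, \del_{\xi'_j} \ell(x, \xi', 0).
  \end{equation*}
  For each $x$ the polynomials $\del_{\xi'_j} \ell(x, \cdot, 0)$ are linearly independent over $\R$. Otherwise $\ell(x, \cdot, 0)$ would be constant along a real direction and would vanish on it, contradicting Lemma~\ref{lem:maximal}. Cramer's rule now gives (1). It also gives (2), because the $[X_i, X_j]$ span the same space as the $T_l$.

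  Every differential operator has a unique expansion in the ordered monomials $X_1^{\alpha_1} \cdots X_d^{\alpha_d} T^\beta$. For $L$ the coefficients lie in $\A$, by (1). Since $L$ is a combination of words of length at most $m$ in $X$, only monomials with $|\alpha| + 2 |\beta| \leq m$ occur. Substituting (2) we get (3).
\end{proof}

The next result turns~\eqref{eq:F} into a linear system whose coefficients involve roughly half as many derivatives of $u$ as its unknown. It is an elementary form of Bony's paralinearization~\cite{bony}. We let $D$ be a finite family of real-analytic vector fields spanning $TM$; on $\R^n$ we take the coordinate fields.

\begin{Prop}
  \label{prop:prolong}
  Suppose that $L = \sum_{|I| \leq m} A_I X^I$, where the $A_I$ and the coefficients of the $X_j$ belong to $\A$. There is $r_1$ such that, for every $K \geq 1$, the vector $U \dfn (D^\alpha u)_{|\alpha| \leq 2K}$ solves a system
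  \begin{equation}
    \label{eq:prolonged}
    \LL U = G, \qquad \LL = \mathrm{diag}(L, \ldots, L) + \sum_{|I| < m} B_I X^I,
  \end{equation}
  in which $G$ and all the coefficients of $\LL$ belong to $\A_{K + r_1}$.
\end{Prop}
\begin{proof}
  If $|\alpha| \leq K$ then $L D^\alpha u \in \A_{K + m}$, so let $K < |\alpha| \leq 2K$. When we expand $D^\alpha [F(x, j^m v)]$ in coordinates, no term contains two derivatives of $v$ of order greater than $K + m$. Thus
  \begin{equation*}
    D^\alpha [F(x, j^m v)] = \sum_{|\gamma| > K + m} G_\gamma(x, j^{K + m} v) \, \del^\gamma v + G_0(x, j^{K + m} v).
  \end{equation*}
  Put $Q \dfn \sum G_\gamma(x, j^{K + m} u) \del^\gamma$. Taking $v = u$ we get $Q u \in \A_{K + m}$. Linearizing at $u$ we see that $D^\alpha L - Q$ has order at most $K + m$.

  By Leibniz's rule $D^\alpha L = \sum_\beta L_\beta D^\beta$, where $\beta$ runs over the subwords of $\alpha$ and $L_\beta$ is the iterated commutator of $L$ with the remaining letters. Let $P$ be the sum of the terms with $|\beta| > K$. Each of them involves fewer than $K$ commutators. Hence $P - Q$, which has order at most $K + m$, has coefficients in $\A_{K + r_1}$ with $r_1$ independent of $K$. It follows that $P u \in \A_{K + r_1}$.

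  The term $\beta = \alpha$ of $P$ is $L D^\alpha$. Consider another one, with $i \dfn |\alpha| - |\beta| \geq 1$. A commutator with a member of $D$ either differentiates a coefficient or replaces one letter by a combination of the $D$'s. So $L_\beta$ is a combination of words of length at most $m$ in $X$ and $D$, with at most $i$ letters $D$. Moving these to the right we obtain words $X^I D^\gamma$ with $|I| + |\gamma| \leq m$ and $|\gamma| \leq i$. If $|I| = m$ we express the last letter in terms of $D$. Therefore $L_\beta D^\beta u$ is a combination of the $X^I U$ with $|I| < m$. Its coefficients lie in $\A_{K + r_1}$ after enlarging $r_1$, again independently of $K$.
\end{proof}

\subsection{Examples}

\subsubsection{Scalar equations of second order}
\label{exa:scalar}

Let $u$ and $F$ be scalar and $m = 2$. Suppose that the symmetric matrix $(\del F / \del u_{ij})(x, j^2 u(x))$ is nonnegative, has constant rank, and has a fat distribution $H$ as its range. Locally $L = \sum Y_j^2 + Y_0 + c$, where $Y_1, \ldots, Y_d$ is a frame of $H$ and $Y_0$ is a real vector field. The latter is a combination of the $Y_j$ and the $Y_i Y_j$. For such operators~\eqref{eq:maximal} holds with $m = 2$ by the theorem of Rothschild and Stein~\cite{rs}. Hence $(F, u)$ belongs to class $\mathcal{S}$.

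In particular this covers semilinear equations $\Delta_H u = f(x, u)$ for a real-analytic sub-Laplacian on a fat distribution. Among them are the Yamabe equations of CR geometry ($\kappa = 1$) and of quaternionic contact geometry ($\kappa = 3$). By Lemma~\ref{lem:maximal}, systems $\Delta_H u = f(x, u, Xu)$ are in class $\mathcal{S}$ as well.

\subsubsection{Prescribed Levi curvature}
\label{exa:levi}

Let $\Sigma \subset \C^{p + 1}$ be a smooth real hypersurface, given locally by $\varphi \dfn u(z, \mathrm{Re}\, w) - \mathrm{Im}\, w = 0$. Choose an orthonormal basis $Y_1, \ldots, Y_p$ of its holomorphic tangent space depending analytically on $\nabla u$. The normalized Levi form is the Hermitian matrix $\Lambda_{ik} = |\del \varphi|^{-1} \nabla^2 \varphi(Y_i, \overline{Y_k})$. The $j$-th Levi curvature is $e_j(\Lambda)$, the $j$-th elementary symmetric function of its eigenvalues.

Consider the equation $e_j(\Lambda) = k(z, w)$ with $k$ real-analytic. The quadratic form of its linearization is
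\begin{equation*}
  \xi \longmapsto |\del \varphi|^{-1} \sum_{i, i'} \frac{\del e_j}{\del \Lambda_{ii'}} \, \xi(Y_i) \, \overline{\xi(Y_{i'})}, \quad \xi \in T^* \Sigma.
\end{equation*}
If $j = 1$ or $\Lambda > 0$, the matrix $(\del e_j / \del \Lambda_{ii'})$ is positive definite. The form is then nonnegative, and its range is the complex tangent bundle of $\Sigma$. This is a contact structure exactly when $\Lambda$ is invertible, in which case the previous example applies. Here $H$ depends on $\nabla u$.

\section{From symplectic geometry to majorant estimates}
\label{sec:symplectic}

Let $(F, u)$ belong to class $\mathcal{S}$. Fix $R > 0$ such that Lemma~\ref{lem:frame} holds near $\{ |x| \leq 2R \}$. For a parameter $b \in \R^n$ with $|b| \leq R/2$ we set
\begin{equation*}
  \rho(x) \dfn R^2 - |x - b|^2, \qquad \sigma \dfn \rho^{m + 1}, \qquad S \dfn \{ \rho \geq 0 \} \times \mathbb{S}^{\kappa - 1}.
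\end{equation*}
Points of $S$ are written $(x, \theta)$, and $S$ carries the product measure. Elements of $\A$ may now depend on $\theta$ and $b$. Besides the $X_j$, which do not act on $\theta$, we use the vector fields
\begin{equation*}
  T_\theta \dfn \sum_l \theta_l T_l, \qquad Z_l \dfn T_l - \theta_l T_\theta, \qquad V_l \dfn \del_{\theta_l} - \theta_l \sum_q \theta_q \del_{\theta_q}.
\end{equation*}
Notice that $[V_l, T_\theta] = Z_l$. We write $E$ for the column $(X, Z, V)$. If $\kappa = 1$ then $Z$ and $V$ vanish, and much of what follows is void.

\begin{Lem}
  \label{lem:W}
  There is a vector field
  \begin{equation*}
    W = \sigma^2 T_\theta + \sum_j \mu_j X_j + \sum_l \nu_l V_l, \qquad \mu_j, \nu_l \in \rho^{2m + 1} \A,
  \end{equation*}
  such that $[E, W] = \Gamma E$ with $\Gamma \in \rho^{2m} \A$. The rows of $\Gamma$ corresponding to $V$ can be chosen so that
  \begin{equation}
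    \label{eq:VW}
    [V_l, W] = \sigma^2 Z_l + (\text{a combination of $X$ and $V$ with coefficients in $\rho^{2m} \A$}).
  \end{equation}
\end{Lem}
\begin{proof}
  Let $\omega_l \dfn \dd t_l - \sum_j h_{jl} \dd y_j$, $\vartheta \dfn \sum \theta_l \omega_l$ and $\Theta \dfn \sum \theta_l \, \dd \omega_l$. The members of $E$ span $\ker \vartheta$, and fatness says that $\Theta$ is nondegenerate on $H$. Writing $W' \dfn \sigma^2 T_\theta + \sum \mu_j X_j$, we may therefore define $\mu$ and $\nu$ by
  \begin{equation}
    \label{eq:munu}
    \Theta(W', X_i) = - X_i (\sigma^2), \qquad \nu_l = - Z_l (\sigma^2) - \Theta(W', Z_l).
  \end{equation}
  These functions lie in $\rho^{2m + 1} \A$, and $\sum \theta_l \nu_l = 0$ because $\sum \theta_l Z_l = 0$. We have $\vartheta(W) = \sigma^2$, and $\sum \theta_l \dd \theta_l = 0$ on the sphere. Hence the Lie derivative of $\vartheta$ along $W$ is
  \begin{equation*}
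    \dd (\sigma^2) + \sum_l \nu_l \omega_l + \Theta(W', \cdot).
  \end{equation*}
  This form annihilates $V$, and it annihilates $X$ and $Z$ by~\eqref{eq:munu}. So $[E, W]$ takes values in $\ker \vartheta$, and its coefficients lie in $\rho^{2m} \A$.

  A section $\sum \alpha_j X_j + \sum \beta_l T_l + \sum \gamma_l \del_{\theta_l}$ of $\ker \vartheta$ has $\beta \cdot \theta = \gamma \cdot \theta = 0$. It therefore equals $\sum \alpha_j X_j + \sum \beta_l Z_l + \sum \gamma_l V_l$, which gives $\Gamma$. Finally,~\eqref{eq:VW} follows from $[V_l, T_\theta] = Z_l$ and $[V_l, X_j] = 0$.
\end{proof}

All formal series will be taken with respect to this $W$, and $\MM$ denotes the series of Lemma~\ref{lem:transport} for the family $E$. Let $s \dfn n + 2m + 1$. We fix $K$ large, take $U$, $\LL$ and $G$ from Proposition~\ref{prop:prolong}, and set
\begin{equation*}
  r \dfn K + r_1 + 1, \qquad J \dfn (x, \theta, j^r u).
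\end{equation*}
Two things are required of $K$. First, $r + 1 + s \leq 2K$. Second, the finitely many coefficients that arise below from $X$, $Z$, $V$, $W$ and $\rho$ must lie in $\A_{r - s}$. This can be arranged because these coefficients do not depend on $K$.

In the rest of this section we assume that
\begin{equation}
  \label{eq:bootstrap}
  | \wh{J} - J |_0 \leq \delta \quad \text{and} \quad \tau \leq \tau_0,
\end{equation}
where first $\delta > 0$ and then $\tau_0 > 0$ are chosen small. These two numbers, and all constants $C$, are independent of $N$, $\tau$ and $b$. We write $O(a^i \sigma^j)$ for a series of the form $a^i \sigma^j g$ with $|g|_0 \leq C$.

\begin{Lem}
  \label{lem:coefficients}
  Under~\eqref{eq:bootstrap} the following hold, where $c$ ranges over any finite set fixed in advance.
  \begin{enumerate}
  \item $|\wh{c}|_j \leq C$ if $c \in \A_{r - j}$ and $0 \leq j \leq s$. Also $|\wh{c} - c|_0 \leq C \tau$ if $c \in \A_{r - 1}$.
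  \item $\wh{\rho} = \rho \varrho$, where $|\varrho|_s \leq C$ and $|\varrho^{-1}|_s \leq C$.
  \item $\MM - \mathrm{Id}$ and its derivatives on $S$ of order less than $m$ are $O(a \sigma)$. Moreover, $\MM = \mathrm{Id} + a \Gamma + O(a^2 \sigma^2)$.
  \item $|\wh{f}|_0 \leq C \| \wh{U} \|$ for every derivative $f$ of $u$ of order at most $r + 1$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  Locally $c = \mathsf{c}(J)$, so $\wh{c} = \sum_\alpha \del^\alpha \mathsf{c}(J) (\wh{J} - J)^\alpha / \alpha!$. By compactness and Cauchy's estimates, $|\wh{c}|_0 \leq C$ when $\delta$ is small. Next apply Lemma~\ref{lem:transport} to the family $D' \dfn (\del_x, V)$, which spans $TS$, and call $\Gamma'$ and $\MM'$ the corresponding matrices. If (1) holds for some $j < s$ then $|\wh{\Gamma'}|_j \leq C$, hence $|\MM'|_j \leq C$. The identity $D' \wh{c} = \MM' \wh{D'c}$ then gives (1) for $j + 1$. The last claim in (1) follows from $\wh{c} - c = \int_0^a \wh{Wc}$.

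  For (2), write $W \rho = \rho c$ with $c \in \A$. Then $\varrho = \exp \int_0^a \wh{c}$.

  By (1) and (2), $\wh{\Gamma} = \rho^{2m} g$ with $|g|_s \leq C$. Hence $\MM - \mathrm{Id} = a \rho^{2m} g'$ with $|g'|_s \leq C$. Fewer than $m$ differentiations leave a factor $\rho^{m + 1} = \sigma$. Moreover,
  \begin{equation*}
    \del_a (\MM - \mathrm{Id} - a \Gamma) = (\MM - \mathrm{Id}) \wh{\Gamma} + \int_0^a \wh{W \Gamma}.
  \end{equation*}
  Since $W \Gamma \in \rho^{4m} \A$ and $4m \geq 2m + 2$, the right-hand side is $O(a \sigma^2)$. This proves (3).

  By Sobolev's inequality, $|\wh{f}|_0 \leq C \sum_{|\gamma| \leq s} \| D'^\gamma \wh{f} \|$. Iterating~\eqref{eq:transport}, we bound this by $C \sum_{|\gamma| \leq s} \| \wh{D'^\gamma f} \|$. Each $D'^\gamma f$ is either zero or a component of $U$, because $r + 1 + s \leq 2K$. This proves (4).
\end{proof}

By (2), powers of $\rho$ can be moved in and out of a hat at the cost of a constant. We shall do so without comment.

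The bracket $[X, W]$ has a component along $Z$. The maximal estimate counts $Z$ as two derivatives $X$, so these terms would make us lose regularity. The next lemma shows that, with the right weight, $Z$ costs only one.

\begin{Lem}
  \label{lem:key}
  Assume~\eqref{eq:bootstrap}. If $f \in \cinfty(S)$ satisfies $V f = \sigma f'$ with $f'$ smooth, then
  \begin{equation}
    \label{eq:key}
    \| a \sigma \wh{Zf} \| \leq C \| \wh{f'} \| + C \sqrt{\tau} \, \big( \| \wh{f} \| + \| \wh{Xf} \| \big).
  \end{equation}
\end{Lem}
\begin{proof}
  Let $\mathcal{E} \dfn \| \wh{f} \| + \| \wh{Xf} \| + \| a \sigma \wh{Zf} \| + \| \wh{f'} \|$ and define the series $\varepsilon \dfn V \wh{f} - a \sigma^2 Z \wh{f}$. By~\eqref{eq:transport},~\eqref{eq:VW} and Lemma~\ref{lem:coefficients}(3),
  \begin{align*}
    E \wh{f} &= \wh{Ef} + O(a \sigma) \wh{Ef}, \\
    V \wh{f} &= \wh{Vf} + a \sigma^2 \wh{Zf} + O(a \sigma) \wh{Xf} + O(a \sigma) \wh{Vf} + O(a^2 \sigma^2) \wh{Ef}.
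  \end{align*}
  In particular $\varepsilon$ is divisible by $\sigma$, and
  \begin{equation}
    \label{eq:conversions}
    \| X \wh{f} \| + \| V \wh{f} \| \leq C \mathcal{E}, \qquad
    \| a \sigma \wh{Zf} \| \leq \| a \sigma Z \wh{f} \| + C \tau \mathcal{E}, \qquad
    \| \sigma^{-1} \varepsilon \| \leq C \| \wh{f'} \| + C \tau \mathcal{E}.
  \end{equation}

  We now estimate the coefficients of $a \sigma Z \wh{f}$. With norms and inner products taken in $L^2(S)$, put
  \begin{gather*}
    z_k \dfn \| \sigma Z f_{k - 1} \|, \qquad y_k \dfn \| f_k \| + \| X f_k \| + \| V f_k \|, \\
    Q_k \dfn \sum_l \langle V_l f_k, Z_l f_{k - 1} \rangle, \qquad Q'_k \dfn \sum_l \langle Z_l f_k, V_l f_{k - 1} \rangle.
  \end{gather*}
  Let $k \geq 1$. Since $V f_k = \sigma^2 Z f_{k - 1} + \varepsilon_k$, we have
  \begin{equation}
    \label{eq:Q1}
    Q_k \geq z_k^2 - z_k \| \sigma^{-1} \varepsilon_k \|.
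  \end{equation}

  The function $f_k$ vanishes on $\del S$ and each $Z_l$ is divergence-free. Integrating by parts, we get $Q_k - Q'_k = \langle f_k, Y f_{k - 1} \rangle$ with
  \begin{equation*}
    Y \dfn - \sum_l \big( [V_l, Z_l] + (\operatorname{div} V_l) Z_l \big).
  \end{equation*}
  This is a combination of the $T_l$, hence of the $X_i X_j$ by Lemma~\ref{lem:frame}. One more integration by parts gives
  \begin{equation}
    \label{eq:Q2}
    | Q_k - Q'_k | \leq C y_k y_{k - 1}.
  \end{equation}

  For the sum we write $w \dfn f_{k - 1}$ and use $k f_k = W w$:
  \begin{equation*}
    k (Q_k + Q'_k) = \sum_l \Big( \int_S W (V_l w \cdot Z_l w) + \langle [V_l, W] w, Z_l w \rangle + \langle [Z_l, W] w, V_l w \rangle \Big).
  \end{equation*}
  The field $W$ vanishes on $\del S$ and $|\operatorname{div} W| \leq C \sigma$, so the first terms are at most $C y_{k - 1} z_k$. By~\eqref{eq:VW} the second terms add up to at most $z_k^2 + C y_{k - 1} z_k$. Since $|\Gamma| \leq C \sigma$, the third terms are at most $C y_{k - 1} (z_k + y_{k - 1})$. As $k \geq 1$, we obtain
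  \begin{equation}
    \label{eq:Q3}
    Q_k + Q'_k \leq z_k^2 + C y_{k - 1} (z_k + y_{k - 1}).
  \end{equation}

  By~\eqref{eq:Q1}--\eqref{eq:Q3},
  \begin{equation*}
    2 z_k^2 - 2 z_k \| \sigma^{-1} \varepsilon_k \| \leq 2 Q_k \leq z_k^2 + C y_{k - 1} (z_k + y_{k - 1} + y_k),
  \end{equation*}
  and therefore $z_k \leq C ( \| \sigma^{-1} \varepsilon_k \| + y_{k - 1} + \sqrt{y_k y_{k - 1}} )$. We multiply by $\tau^k$ and sum over $1 \leq k \leq N$, using
  \begin{equation*}
    2 \tau^k \sqrt{y_k y_{k - 1}} \leq \sqrt{\tau} \, (\tau^k y_k + \tau^{k - 1} y_{k - 1}).
  \end{equation*}
  Together with~\eqref{eq:conversions} this yields $\| a \sigma \wh{Zf} \| \leq C \| \wh{f'} \| + C \sqrt{\tau} \, \mathcal{E}$. For $\tau_0$ small the term $\| a \sigma \wh{Zf} \|$ contained in $\mathcal{E}$ is absorbed.
\end{proof}

\section{Analytic vectors for the contact field}
\label{sec:vectors}

We keep the notation of the previous section and set
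\begin{equation*}
  \NN_j \dfn \sum_{|\beta| = j} \ \sum_{|I| \leq m - j} \| (a \sigma)^j \, \wh{Z^\beta X^I U} \|, \qquad \NN \dfn \NN_0 + \cdots + \NN_m.
\end{equation*}
These are finite sums, so they are finite.

\begin{Lem}
  \label{lem:words}
  Let $E^A$ be a word of length at most $m$ in the letters $X$, $Z$, $V$, with $j$ letters $Z$. Then $E^A U$ is an $\A$-combination of terms $Z^\beta X^I U$ with $|\beta| + |I| \leq m$ and $|\beta| \leq j$. If $j \geq 1$ and the word contains a letter $V$ or has length less than $m$, one can take $|\beta| \leq j - 1$.
\end{Lem}
\begin{proof}
  We have $[X_i, V_l] = 0$ and $[Z_l, Z_q] = 0$. The fields $[X_i, Z_l]$, $[V_l, Z_q]$ and $Z_l$ are combinations of the $T$'s, hence $\A$-combinations of words $X_i X_{i'}$. So interchanging two adjacent letters of different kinds produces only additional words that are no longer and have fewer letters $Z$. Modulo these, which are handled by induction on $j$, we may move the letters $Z$ to the left and the letters $V$ to the right, where they annihilate $U$. If the length is less than $m$, we first replace one letter $Z$ by two letters $X$.
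\end{proof}

\begin{Prop}
  \label{prop:vector}
  There is $\tau_0 > 0$ such that
  \begin{equation}
    \label{eq:vector}
    \sup_S | W^k J | \leq C \tau_0^{-k} k!, \quad \forall k \geq 0, \ |b| \leq R/2.
  \end{equation}
\end{Prop}
\begin{proof}
  Fix $N$ and assume~\eqref{eq:bootstrap} for the moment. We first claim that
  \begin{equation}
    \label{eq:stepA}
    \NN_j \leq C \sqrt{\tau} \, \NN, \quad 1 \leq j \leq m.
  \end{equation}
  Let $g \dfn Z^{\beta'} X^I U$ with $|\beta'| = j - 1$ and $|I| \leq m - j$. If $j = 1$ then $V g = 0$, and the claim is~\eqref{eq:key} for $f = g$.

  If $j \geq 2$ we take $f \dfn \sigma^{j - 1} g$ and $f' \dfn \sigma^{j - 2} V g$. Inequality~\eqref{eq:key} remains true with all the series multiplied by $a^{j - 1}$, as this amounts to lowering $N$. By Lemmas~\ref{lem:words} and~\ref{lem:coefficients},
  \begin{equation*}
    \| a^{j - 1} \sigma^{j - 2} \wh{Vg} \| + \| a^{j - 1} \sigma^{j - 2} \wh{g} \| \leq C \tau \NN, \qquad
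    \| (a \sigma)^{j - 1} \wh{Xg} \| \leq C \NN.
  \end{equation*}
  The functions $f$, $Xf - \sigma^{j - 1} Xg$ and $Zf - \sigma^{j - 1} Zg$ are $\A$-multiples of $\sigma^{j - 2} g$. Hence $\| (a \sigma)^j \wh{Zg} \| \leq C \sqrt{\tau} \NN$, which proves~\eqref{eq:stepA}.

  Next let $|I| \leq m$. Iterating~\eqref{eq:transport}, we see that $X^I \wh{U} - \wh{X^I U}$ is a sum of terms $\mathsf{m}_1 \cdots \mathsf{m}_i \, \wh{E^A U}$ with $i \geq 1$. Here each factor $\mathsf{m}$ is a derivative of order less than $m$ of an entry of $\MM - \mathrm{Id}$. The word $E^A$ has length at most $m$ and at most $i$ letters other than $X$. By Lemmas~\ref{lem:coefficients} and~\ref{lem:words}, such a term is a sum of expressions
  \begin{equation*}
    O(a^i \sigma^i) \, \wh{Z^\beta X^{I'} U}, \qquad |\beta| \leq i, \quad |\beta| + |I'| \leq m.
  \end{equation*}
  Those with $|\beta| = 0$ have norm at most $C \tau \NN$, and the others are controlled by~\eqref{eq:stepA}. Thus
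  \begin{equation}
    \label{eq:stepB}
    \| X^I \wh{U} - \wh{X^I U} \| \leq C \sqrt{\tau} \, \NN, \quad |I| \leq m.
  \end{equation}

  We now use the equation. Write $\LL = \sum_{|I| \leq m} \tilde{A}_I X^I$, where $\tilde{A}_I \in \A_{r - 1}$. From~\eqref{eq:prolonged} we get
  \begin{equation*}
    \LL \wh{U} = \wh{G} + \sum_I \tilde{A}_I \big( X^I \wh{U} - \wh{X^I U} \big) - \sum_I \big( \wh{\tilde{A}_I} - \tilde{A}_I \big) \wh{X^I U}.
  \end{equation*}
  By~\eqref{eq:stepB} and Lemma~\ref{lem:coefficients}(1), $\| \LL \wh{U} \| \leq C + C \sqrt{\tau} \NN$.

  For $k \geq 1$ the coefficient $U_k$ is divisible by $\rho^{2m + 1}$. For each fixed $\theta$, its extension by zero is thus a compactly supported function of class $\mathscr{C}^{2m}$, and~\eqref{eq:maximal2} applies to it. Since $k U_k = W U_{k - 1}$ and $W$ vanishes on $\del S$,
  \begin{equation*}
    \| U_k \|_{L^2_\theta H^{-1}_x} \leq C \big( \| U_{k - 1} \|_{L^2} + \| V U_{k - 1} \|_{L^2} \big).
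  \end{equation*}
  Moreover $\| V \wh{U} \| \leq C \NN$, because $VU = 0$ gives $V \wh{U} = O(a \sigma) \wh{EU}$. We integrate the square of~\eqref{eq:maximal2} in $\theta$, take square roots, multiply by $\tau^k$ and sum over $1 \leq k \leq N$. The term $k = 0$ contributes a constant, so
  \begin{equation*}
    \sum_{|I| \leq m} \| X^I \wh{U} \| \leq C + C \| \LL \wh{U} \| + C \tau \NN \leq C + C \sqrt{\tau} \, \NN.
  \end{equation*}
  Together with~\eqref{eq:stepA} and~\eqref{eq:stepB} this gives $\NN \leq C + C \sqrt{\tau} \NN$. Hence $\NN \leq C$ if $\tau_0$ is small.

  The components of $WJ$ are $\A_r$-combinations of $1$ and $j^{r + 1} u$. By Lemma~\ref{lem:coefficients}(4),
  \begin{equation*}
    | \wh{J} - J |_0 \leq \tau | \wh{WJ} |_0 \leq C \tau (1 + \NN) \leq C \tau.
  \end{equation*}
  Decreasing $\tau_0$, we conclude that~\eqref{eq:bootstrap} implies $| \wh{J} - J |_0 \leq \delta / 2$. For fixed $N$ and $b$, the quantity $| \wh{J} - J |_0$ is a continuous function of $\tau$ that vanishes at $\tau = 0$. It therefore stays below $\delta$ up to $\tau = \tau_0$. Since $\tau_0$ does not depend on $N$ or $b$, we obtain~\eqref{eq:vector}.
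\end{proof}

So $u$ is analytic along the projections of the orbits of $W$. By varying $\theta$ and $b$ we reach all directions.

\begin{Thm}
  \label{thm:main}
  Let $u$ be a smooth solution of the real-analytic system~\eqref{eq:F} on an open subset of $\R^n$. Suppose that the linearization at $u$ is maximally hypoelliptic of order $m$ with respect to a smooth fat distribution $H$. Then $u$ is real-analytic, and so is $H$.
\end{Thm}
\begin{proof}
  It suffices to prove that $u$ is analytic at the origin; the claim on $H$ then follows from Lemma~\ref{lem:frame}. Let $\Psi^b_a$ be the flow of $W$. It preserves $S$, since $W$ vanishes on $\del S$. By~\eqref{eq:vector} and Taylor's formula,
  \begin{equation}
    \label{eq:taylor}
    J(\Psi^b_a(x, \theta)) = \sum_{k \geq 0} J_k(x, \theta, b) \, a^k, \quad - \tau_0 < a < \tau_0.
  \end{equation}

  We claim that, for fixed $x$, this is analytic in $(a, \theta, b)$. Let $\Delta(x, \theta) \neq 0$ be the determinant of $\Theta$ on $H_x$ in the frame $X$. By~\eqref{eq:munu}, the coefficients of $\Delta W$ are polynomials in $(\theta, b)$ of bounded degree, depending smoothly on $x$. By induction, $\Delta^{2k} J_k$ is a polynomial in $(\theta, b)$ of degree at most $Ck$ for $k \geq 1$. In stereographic coordinates $\zeta$ centered at a point $\theta_0$ of the sphere we therefore have
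  \begin{equation*}
    J_k = \frac{P_k(\zeta, b)}{q(\zeta)^k}, \qquad \deg P_k \leq C k,
  \end{equation*}
  where $q$ is a polynomial with $q(0) \neq 0$. By~\eqref{eq:vector}, $|P_k| \leq C^k$ on a fixed real cube centered at $(\zeta, b) = 0$, uniformly for $|x| \leq R/4$.

  Recall Bernstein's inequality: a polynomial of degree $k$ that is bounded by $1$ on $[-1, 1]$ is bounded by $C^k$ on the disc of radius $2$. Applying it in each variable, we get $|J_k| \leq C^k$ on a fixed complex neighborhood of $(\zeta, b) = 0$. Hence there is $\tau_1 > 0$ such that, for each $|x| \leq R/4$, the function~\eqref{eq:taylor} is analytic in $(a, \theta, b)$ near $(- \tau_1, \tau_1) \times \{ (\theta_0, 0) \}$.

  Let $\Phi_x(a, \theta, b) \in \R^n$ be the $x$-component of $\Psi^b_a(x, \theta)$. Since $x$ and $u$ are components of $J$, both $\Phi_x$ and $u \circ \Phi_x$ are analytic there. Moreover $\Phi$ is smooth in all the variables, and $\Phi_x = x + a W'(x, \theta, b) + O(a^2)$.

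  The map $(\lambda, \theta, b) \mapsto \lambda W'(0, \theta, b)$ is a submersion at $(1, \theta_0, 0)$. Indeed, $W' = \sigma^2 T_\theta$ modulo $H$, so the variations of $(\lambda, \theta)$ cover $\R^n / H_0$. At $x = 0$ the value $\sigma^2 = (R^2 - |b|^2)^{2m + 2}$ is stationary at $b = 0$, while $\nabla_x \sigma^2 = (4m + 4)(R^2 - |b|^2)^{2m + 1} b$. By~\eqref{eq:munu}, the variations of $b$ then cover $H_0$.

  The maps $(\lambda, \theta, b) \mapsto a_0^{-1} (\Phi_x(\lambda a_0, \theta, b) - x)$ converge in $\mathscr{C}^1$ to this submersion as $(a_0, x) \to 0$. So $\Phi_x$ is a submersion at $(a_0, \theta_0, 0)$ whenever $a_0 > 0$ and $|x|$ are small. By the implicit function theorem, for small $a_0$ there is $x = O(a_0)$ with $\Phi_x(a_0, \theta_0, 0) = 0$. For this $x$ the map $\Phi_x$ has an analytic right inverse $\psi$ near the origin, and $u = (u \circ \Phi_x) \circ \psi$ is analytic there.
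\end{proof}

Examples~\ref{exa:scalar} and~\ref{exa:levi} now yield:

\begin{Cor}
  \label{cor:applications}
  \leavevmode
  \begin{enumerate}
  \item Let $u$ be a smooth solution of a real-analytic scalar equation $F(x, u, \nabla u, \nabla^2 u) = 0$. If $(\del F / \del u_{ij})$ is nonnegative and of constant rank along $u$, and its range is fat, then $u$ is real-analytic.
  \item Let $\Sigma \subset \C^{p + 1}$ be a smooth hypersurface whose $j$-th Levi curvature is the restriction of a real-analytic function. If $\Sigma$ is strictly pseudoconvex, or if $j = 1$ and $\Sigma$ is Levi nondegenerate, then $\Sigma$ is real-analytic.
  \item On a real-analytic manifold that is strictly pseudoconvex CR or quaternionic contact, smooth positive solutions of the Yamabe equation are real-analytic.
  \end{enumerate}
\end{Cor}

In particular, the Lipschitz graphs in $\C^2$ with nonvanishing Levi curvature $k$ that are proved smooth in~\cite{clm} are real-analytic when $k$ is. Nonvanishing is needed: the hypersurface $\mathrm{Im}\, w = h(\mathrm{Re}\, w)$ is Levi-flat for every smooth $h$.

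Likewise, fatness cannot be weakened to $H + [H, H] = TM$, even for linear equations. The operator $\del_x^2 + (\del_y + x \del_t)^2 + \del_z^2$ is maximally hypoelliptic, and the example of~\cite{bg} provides smooth non-analytic solutions independent of $y$.

\section{A global result and an application to group actions}
\label{sec:global}

On a compact manifold no localization is needed. Fatness can then be replaced by the existence of global vector fields that preserve the module generated by $X$.

\begin{Thm}
  \label{thm:global}
  Let $M$ be a compact real-analytic manifold, and let $X_1, \ldots, X_d$ and $W_1, \ldots, W_p$ be real-analytic vector fields that together span $TM$. Suppose that $X$ satisfies H\"ormander's condition, and that each $[X_j, W_l]$ is a combination of $X_1, \ldots, X_d$ with real-analytic coefficients. Let $u \in \cinfty(M)$ solve a real-analytic system
  \begin{equation*}
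    F \big( x, (X^I u)_{|I| \leq m} \big) = 0
  \end{equation*}
  whose linearization at $u$ is maximally hypoelliptic of order $m$ with respect to $X$. Then $u$ is real-analytic.
\end{Thm}
\begin{proof}
  Proposition~\ref{prop:prolong} applies, with $D \dfn (X, W_1, \ldots, W_p)$. We run the proof of Proposition~\ref{prop:vector} with
  \begin{equation*}
    S \dfn M, \qquad \rho = \sigma \dfn 1, \qquad E \dfn X, \qquad D' \dfn D, \qquad W = W_z \dfn \sum_l z_l W_l.
  \end{equation*}
  The vector $z$ in the unit ball of $\R^p$ takes the place of $b$. We set $J \dfn (\iota, (D^\alpha u)_{|\alpha| \leq r})$, where $\iota$ is a real-analytic embedding of $M$ in a Euclidean space~\cite{grauert}. The relation $[E, W] = \Gamma E$ holds by hypothesis, and Lemma~\ref{lem:coefficients} holds with the same proof. There are no letters $Z$ or $V$, so $\NN = \NN_0$, and neither Lemma~\ref{lem:key} nor~\eqref{eq:stepA} is needed. The argument from~\eqref{eq:stepB} on is unchanged. It shows that~\eqref{eq:bootstrap} holds at $\tau = \tau_0$ for every $N$. By Lemma~\ref{lem:coefficients}(1) with $c = u$,
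  \begin{equation*}
    \| W_z^k u \|_{\mathscr{C}^s(M)} \leq C \tau_0^{-k} k!, \quad z \in \R^p, \ |z| \leq 1.
  \end{equation*}

  Since $W_z^k u$ is a homogeneous polynomial of degree $k$ in $z$, Bernstein's inequality shows that $v(z, x) \dfn \sum_k W_z^k u(x) / k!$ is holomorphic near $0 \in \C^p$ with values in $\mathscr{C}^s(M)$. For real $z$ we have $v(z, x) = u(\exp(W_z) x)$. Hence, for real $z$ and then for complex $z$ by analytic continuation,
  \begin{equation*}
    \del_{\bar{z}_l} v = 0, \qquad \del_{z_l} v = W_l^z v, \qquad F^z(x, j^m_x v) = 0.
  \end{equation*}
  Here $F^z$ is the pullback of the equation by $\exp W_z$, and $W_l^z \dfn (\del_x \exp W_z)^{-1} \del_{z_l} \exp W_z$. Both are analytic in all their arguments, and $F^0 = F$, $W_l^0 = W_l$.

  Regard this as a system in the real variables $(\mathrm{Re}\, z, \mathrm{Im}\, z, x)$, and differentiate the first two groups of equations $m - 1$ times so that all have order $m$. At $z = 0$ the linearized system has injective principal symbol. Indeed, a characteristic covector has no component along $z$, by the first group. It annihilates the $W_l$, by the second. It annihilates the $X_j$, by Lemma~\ref{lem:maximal}. So it vanishes.

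  Near a point $(0, x_0)$ we apply to the system the adjoint of its principal part frozen at that point. The result is a determined real-analytic elliptic system of order $2m$ for $v$, which is of class $\mathscr{C}^{2m + 1}$. Such solutions are real-analytic~\cite{morrey}. Hence $u = v(0, \cdot)$ is real-analytic.
\end{proof}

We finish with the setting of~\cite{afr}.

\begin{Cor}
  Let $T$ be a compact real-analytic manifold and $G$ a compact Lie group. Let $X_1, \ldots, X_d$ be $G$-invariant real-analytic vector fields on $T \times G$ that satisfy H\"ormander's condition and whose projections span the tangent bundle of $T$. If $(a_{ij})$ is positive definite, and $a_{ij}$ and $f$ are real-analytic, then every smooth solution on $T \times G$ of the scalar equation
  \begin{equation*}
    \sum_{i, j} a_{ij}(x, u, Xu) \, X_i X_j u = f(x, u, Xu)
  \end{equation*}
  is real-analytic.
\end{Cor}
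\begin{proof}
  Take for $W_l$ the generators of the action of $G$. They commute with the $X_j$ and, together with them, span the tangent bundle. The linearization is a sum of squares of vector fields generating the same module as $X$, plus terms of order at most one in $X$. It is therefore maximally hypoelliptic by~\cite{rs}, and Theorem~\ref{thm:global} applies.
\end{proof}

\end{document}
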